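\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\K}{\mathbf K}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pa}{par}

\begin{document}

\title{On real structures of simple nuclear $C^*$-algebras isomorphic to their opposites}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a simple, separable, unital, nuclear $C^*$-algebra which is isomorphic to its opposite algebra but is not the complexification of a real $C^*$-algebra. More precisely, the least order of an anti-automorphism of a simple unital AH algebra can be any of $4,8,16,\dots$ or $\infty$. The obstruction comes from the Chern polynomials of projections, specialized to a formally real field.
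\end{abstract}

\section{Introduction}

A $C^*$-algebra $A$ is the complexification of a real $C^*$-algebra exactly when it has an anti-automorphism of order two (see \cite{Ro}). This can fail in two ways. There may be no anti-automorphism at all, as for the factor of Connes (\cite{Co}). There may also be anti-automorphisms, none of which is an involution, as for the $\mathrm{II}_1$ factor of Jones (\cite{J}). We are concerned with the second phenomenon in the nuclear setting.

\begin{question}
Let $A$ be a simple separable nuclear $C^*$-algebra which is isomorphic to its opposite algebra. Does $A$ have a real structure? Does it at least have an anti-automorphism of finite order?
\end{question}

The first phenomenon was found among continuous-trace algebras and among simple separable algebras by Phillips (\cite{P1}, \cite{P2}), and among simple separable exact algebras by Phillips and Viola (\cite{PV}). Assuming Jensen's diamond principle, Farah and Hirshberg found it among simple nuclear algebras which are not separable (\cite{FH}). The arguments of \cite{P2} and \cite{PV} pass to the factor generated by a trace. They cannot carry Jones's theorem over to nuclear algebras, because that factor is then hyperfinite and has a real structure. For real structures in the purely infinite case, see the classification of Boersema, Ruiz and Stacey (\cite{BRS}). We show that both parts of Question 1.1 have a negative answer.

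In Section 2, we construct the counterexamples (Theorem 2.2). They are variants of Villadsen's algebras of the second type (\cite{V}). Twisting point evaluations by bundles with nonzero Euler class is Villadsen's idea, developed further by R\o rdam (\cite{R}). Coupling several inductive systems through point evaluations, in order to restrict the symmetries of the limit, was done by Hirshberg and Phillips (\cite{HP}).

In Section 3, we prove the property on which the counterexamples rest: the limit still distinguishes a certain homogeneous subalgebra from its opposite, through the parity of a rank (Theorem 3.2). The field used in that proof is constructed in the appendix.

We end this introduction by fixing the terminology.

\begin{definition}
An {\bf anti-automorphism} of $A$ is a linear $*$-preserving bijection $\beta:A\to A$ with $\beta(ab)=\beta(b)\beta(a)$. A {\bf real structure} is an anti-automorphism with $\beta^2=\mathrm{id}$.
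\end{definition}

The formula $\theta(a)=\beta(a^*)$ matches anti-automorphisms with conjugate-linear $*$-automorphisms. If $A$ is not commutative, $\beta$ and $\theta$ have the same order. We let them act on $K_0(A)$ by applying $\theta$ to the entries of a projection. For a Hermitian vector bundle $E$, we write $\bar E$ for the conjugate bundle and $\End(E)$ for the $C^*$-algebra of bundle endomorphisms.

\section{A counterexample}

\subsection{A chiral vector bundle}

Let $Y$ be the torus of dimension 17 and let $v_1,\dots,v_{17}$ be a basis of $H^1(Y;\Z)$. Define $\Omega_j\in H^{2j}(Y;\Z)$ by:
\[
\Omega_2=v_3v_4v_5v_6,\qquad \Omega_3=v_1v_2v_3v_4v_5v_6,
\]
\[
\Omega_4=v_1v_7v_8\cdots v_{13},\qquad \Omega_5=v_2v_7v_8\cdots v_{15},\qquad \Omega_6=(v_1+v_2)v_7v_8\cdots v_{17}.
\]
If $L$ is a line bundle with $c_1(L)=v_iv_j$, then $\ch(L-1)=v_iv_j$. Taking sums of products, we see that each $\Omega_j$ is the Chern character of a class in $K^0(Y)$. On a connected finite complex of dimension $d$, every $K$-theory class of rank at least $d/2$ is the class of a bundle (\cite{Hu}). Hence there is a bundle $\xi$ of rank 9 on $Y$ with:
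\[
\ch(\xi)=9+\sum_{j=2}^6\Omega_j,\qquad \ch(\bar\xi)=9+\sum_{j=2}^6(-1)^j\Omega_j .
\]

\begin{proposition}
Let $\K$ be a field of characteristic zero in which $-1$ is not a square. No graded algebra endomorphism $g$ of $H^*(Y;\K)$ satisfies $g(\Omega_j)=(-1)^j\Omega_j$ for $j=2,\dots,6$.
\end{proposition}

\begin{proof}
Let $S_j\subset H^1(Y;\K)$ be the span of the factors of $\Omega_j$. Such a $g$ maps $S_j$ onto itself with determinant $(-1)^j$. The intersections of $S_3$ with $S_4$, $S_5$ and $S_6$ are the lines through $v_1$, $v_2$ and $v_1+v_2$. So $g$ acts on $\langle v_1,v_2\rangle$ by a scalar $\gamma$. Since $S_3=\langle v_1,v_2\rangle\oplus S_2$, we get $\gamma^2=-1$.
\end{proof}

We put $B=\End(\xi)$ and $\bar B=\End(\bar\xi)$. A conjugate-linear $*$-homomorphism on $B$ is the same thing as a $*$-homomorphism on $\bar B$.

\subsection{A counterexample}

Fix $q\in\{4,8,16,\dots\}\cup\{\infty\}$ and put $q_n=\min(2^{n+1},q)$ for $n\geq0$.

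{\it The multiplicities.} For each power of two $N$ with $4\leq N\leq q$, choose a prime $\ell_N\equiv1\pmod N$, these primes being distinct. Choose a primitive $N$-th root of unity $\zeta_N$ in the ring $\Z_{\ell_N}$ of $\ell_N$-adic integers. Then choose polynomials
\[
m_n(s)=\sum_{d=0}^{q_n-1}m_{n,d}s^d,\qquad b_n(s)=1+2m_n(s),
\]
where the $m_{n,d}$ are positive integers, such that:
\begin{align}
b_n(s)&\equiv s-\zeta_N \pmod{\ell_N} &&\text{for } 4\leq N\leq q_n,\label{cong}\\
|b_n(\omega)|&\geq(1-2^{-n-1})\,b_n(1) &&\text{for all complex $\omega$ with } |\omega|=1.\label{big}
\end{align}
The Chinese remainder theorem gives (\ref{cong}). Adding to $m_{n,0}$ a large multiple of the primes involved gives (\ref{big}). Put:
\[
r_0=9,\qquad r_{n+1}=r_nb_n(1),\qquad k_{n+1}=r_nm_n(1).
\]

{\it The spaces.} Let $h$ be a positive integer. Put $d_n=2^nk_nh$ and
\[
Y_n=Y\times\mathbf HP^{d_1}\times\dots\times\mathbf HP^{d_n}.
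\]
Let $\eta_n$ be the tautological quaternionic line bundle on $\mathbf HP^{d_n}$. It is a complex bundle of rank 2 with an antiunitary automorphism $\mathbf j$ of square $-1$. With $e_n=c_2(\eta_n)$ we have $H^*(\mathbf HP^{d_n};\Q)=\Q[e_n]/(e_n^{d_n+1})$. Choose points $y_n\in Y_n$ such that, for every $l$, the projections to $Y_l$ of the $y_n$ with $n\geq l$ are dense. Pull-backs along projections are omitted from the notation.

{\it The algebras.} For $i\in\Z$, let $E_{0,i}$ be $\xi$ if $i$ is even and $\bar\xi$ if $i$ is odd. Define bundles on $Y_{n+1}$ by:
\[
E_{n+1,i}=E_{n,i}\oplus\bigoplus_{d=0}^{q_n-1}\big(E_{n,i+d}|_{y_n}\big)^{\oplus m_{n,d}}\otimes\eta_{n+1}.
\]
The bundle $E_{n,i}$ has rank $r_n$ and depends only on the parity of $i$. Moreover:
\begin{equation}\label{unit}
E_{n,0}\cong\xi\oplus\eta_1^{\oplus k_1}\oplus\dots\oplus\eta_n^{\oplus k_n}.
\end{equation}
Let $A_n=\bigoplus_{i\in\Z/q_n}\End(E_{n,i})$, so that $A_0=B\oplus\bar B$. Define unital embeddings $\varphi_n:A_n\to A_{n+1}$ by:
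\begin{equation}\label{conn}
\varphi_n(a)_i=a_i\oplus\bigoplus_{d=0}^{q_n-1}a_{i+d}(y_n)^{\oplus m_{n,d}}\otimes1,
\end{equation}
where the indices on the right are read modulo $q_n$. The limit $A=A(h)$ is a unital AH algebra. In particular it is separable and nuclear.

{\it The ranks.} Let $L_n$ be the group of functions $\Z\to\Z$ of period $q_n$, and let $V=\bigcup_nL_n\otimes\Q$. Let $s$ act by $(sf)(i)=f(i+1)$. Taking the rank in each summand gives a surjection $K_0(A_n)\to L_n$, under which $\varphi_n$ becomes $b_n(s)$. By (\ref{big}), the operator $D_n=b_{n-1}(s)\cdots b_0(s)$ is invertible on $V$. So we have a surjection
\[
\rk:K_0(A)\to G,\qquad G=\bigcup_nD_n^{-1}L_n\subset V.
\]
Since $b_n\equiv1\pmod2$, there is a well defined homomorphism
\[
\pa:G\to\Z/2,\qquad \pa(D_n^{-1}f)=f(0)\bmod2\quad(f\in L_n).
\]
We call a projection $p\in A$ {\bf even} or {\bf odd} according to the value of $\pa(\rk[p])$. The unit $1_B$ of $B$ is odd, since $\rk[1_B]$ is the indicator function $\chi$ of the even integers.

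\begin{theorem}
For all sufficiently large $h$, the algebra $A$ is simple and has an anti-automorphism of order $q$. If $q$ is finite, every anti-automorphism of $A$ acts on $K_0(A)$ with infinite order or with order divisible by $q$. If $q=\infty$, every anti-automorphism of $A$ acts on $K_0(A)$ with infinite order.
\end{theorem}

In every case $A$ is isomorphic to its opposite and has no real structure. The size of $h$ matters only in the last step of the proof. There we use Theorem 3.2, which says that $\psi(1)$ is even for every $*$-homomorphism $\psi:\bar B\to A$.

\begin{proof}
1) {\it $A$ is simple.} Let $0\neq a\in A_l$. For some $n\geq l$, a component of the image of $a$ in $A_n$ is nonzero at $y_n$. All $m_{n,d}$ are positive, so the image of $a$ in $A_{n+1}$ is nonzero in every fibre of every summand. It therefore generates $A_{n+1}$ as an ideal. Every nonzero closed ideal of $A$ contains such an $a$, so $A$ is simple.

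2) {\it An anti-automorphism of order $q$.} Let $J_{0,i}:E_{0,i}\to E_{0,i+1}$ be the tautological antiunitary between a bundle and its conjugate. Define antiunitaries $J_{n,i}:E_{n,i}\to E_{n,i+1}$ by:
\[
J_{n+1,i}=J_{n,i}\oplus\bigoplus_dJ_{n,i+d}(y_n)^{\oplus m_{n,d}}\otimes\mathbf j .
\]
They depend only on the parity of $i$. By induction, the composite of four consecutive ones is the identity. The formula $\theta_0(a)_{i+1}=J_{n,i}a_iJ_{n,i}^{-1}$ defines conjugate-linear $*$-automorphisms of the $A_n$ which commute with (\ref{conn}). They permute the $q_n$ summands cyclically, and $\theta_0^4$ just shifts the indices by 4. Hence their limit has order $q$.

3) {\it The kernel of $\rk$ consists of the classes which vanish on all tracial states.} A tracial state of $A_n$ is an average of normalized traces of fibres, so it vanishes on classes of rank zero. Conversely, let $x\in K_0(A_l)$ have rank function $f\neq0$. Its rank function in $A_n$ is $f_n=b_{n-1}(s)\cdots b_l(s)f$, which still has period $q_l$. By (\ref{big}) and Parseval's identity on $\Z/q_l$:
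\[
\frac{\|f_n\|_2}{r_n}\geq\frac{\|f\|_2}{r_l}\prod_{j\geq0}(1-2^{-j-1})>0 .
\]
So there are $c>0$ and normalized fibre traces $\tau_n$ on $A_n$ with $|\tau_n(x)|\geq c$ for all $n\geq l$. Extend the $\tau_n$ to states of $A$. A weak-$*$ cluster point is a tracial state which does not vanish on $x$.

Now let $\theta$ be any conjugate-linear $*$-automorphism of $A$. It permutes the tracial states by $\tau\mapsto\overline{\tau\circ\theta}$. Hence it induces an automorphism $\alpha$ of $G$, and of $V=G\otimes\Q$. Assume that $\alpha$ has finite order, and fix a power of two $N$ with $4\leq N\leq q$. It remains to show that $N$ divides the order of $\alpha$.

4) {\it An eigenvector of $\alpha$.} Write $\ell=\ell_N$ and $\zeta=\zeta_N$. Let $v\in V\otimes\Q_\ell$ be the function $v(i)=\zeta^i$, so that $sv=\zeta v$. Suppose $q_n\geq N$. The polynomial $s^{q_n}-1$ has simple roots modulo $\ell$, so:
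\[
L_n\otimes\Z_\ell=\Z_\ell v\oplus L_n',\qquad L_n'=(s-\zeta)(L_n\otimes\Z_\ell),
\]
and $s-\zeta$ is invertible on $L_n'$. By (\ref{cong}), $b_n(s)$ is invertible on $L_n'$ and multiplies $v$ by a multiple of $\ell$, which is nonzero by (\ref{big}). The quotient $L_{n+1}'/L_n'$ is torsion free, because $L_{n+1}/L_n$ is. It follows that the elements of $G\otimes\Z_\ell$ divisible by all powers of $\ell$ form exactly the line $\Q_\ell v$. Thus $\alpha v=\gamma v$ for a root of unity $\gamma\in\Q_\ell$.

For $0\leq k<N/2$, let $\delta_k\in V$ take the value $1$ on $k+N\Z$, the value $-1$ on $k+N/2+N\Z$, and $0$ elsewhere. Then $v=\sum_k\zeta^k\delta_k$. The functions $\alpha\delta_k$ have rational values, so $\gamma=(\alpha v)(0)$ lies in $\Q(\zeta)$. Hence $\gamma=\zeta^j$ for some $j$, that is, $\alpha v=s^jv$. The $\zeta^k$ with $0\leq k<N/2$ are linearly independent over $\Q$. Therefore $\alpha=s^j$ on the span $V_N$ of the $\delta_k$, which is an $s$-invariant subspace of $V$.

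5) {\it The exponent $j$ is odd.} Take $n$ with $q_n\geq N$. Put $\delta=\sum_{k\text{ even}}\delta_k$ and $f=D_n^{-1}\delta\in G\cap V_N$. Since $N/2$ is even, we have $\delta\equiv\chi\equiv D_n\chi$ modulo $2L_n$. So $f-\chi\in2G$, and:
\[
\pa(\alpha\chi)=\pa(\alpha f)=\pa(s^jf)=\delta(j)=\chi(j)\pmod 2 .
\]
The restriction of $\theta$ to $B$ is a $*$-homomorphism $\bar B\to A$. By Theorem 3.2 the projection $\theta(1_B)$ is even, which means that $\pa(\alpha\chi)=0$. Hence $j$ is odd. So $\gamma$ has order $N$, and $N$ divides the order of $\alpha$.
\end{proof}

\section{The Chern polynomial of projections}

The Chern polynomial of a bundle $F$ of rank $r$ is $c_F(T)=\sum_jc_j(F)T^{r-j}$. By (\ref{unit}):
\begin{equation}\label{cunit}
c_{E_{n,0}}(T)=c_\xi(T)\prod_{j=1}^n(T^2+e_j)^{k_j}.
\end{equation}
If the $e_j$ were invertible, the last product would be a unit among power series in $T$, and only $c_\xi$ would remain. For fixed $h$ the $e_j$ are nilpotent. We therefore treat infinitely many values of $h$ at once.

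Let $\mathcal H$ be an infinite set of positive integers, and put:
\[
R_h=\Q[e_1,e_2,\dots]/(e_j^{d_j+1}:j\geq1),\qquad R=\prod_{h\in\mathcal H}R_h ,
\]
where $d_j=2^jk_jh$. Give $e_j$ the weight $2^{-j}/k_j$. Let $\mathcal S\subset R$ be the multiplicative set of sequences of monomials whose weights are bounded independently of $h$. By Lemma 5.1 there is a ring homomorphism $R\to\K$ to a formally real field which sends no element of $\mathcal S$ to zero.

Let $X$ be a second torus of dimension 17, with basis $a_1,\dots,a_{17}$ of $H^1(X;\Z)$. The ring $\Lambda=H^{\mathrm{ev}}(X\times Y;\K)$ is commutative and local, with nilpotent maximal ideal $\mathfrak n$. The cohomology of $X\times Y$ is finite dimensional. So, applying $R\to\K$ to the coefficient of each power of $T$, we get a ring homomorphism
\begin{equation}\label{spec}
\prod_{h\in\mathcal H}\big(H^{\mathrm{ev}}(X\times Y;\Q)\otimes R_h\big)[T]\longrightarrow\Lambda[[T]].
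\end{equation}
We shall use the Weierstrass preparation theorem (\cite{L}, Chapter IV, \S9). It says that a series in $\Lambda[[T]]$ which is nonzero modulo $\mathfrak n$ is, in a unique way, the product of a unit and a monic polynomial whose other coefficients lie in $\mathfrak n$. The degree of this polynomial is the order of vanishing of the series modulo $\mathfrak n$.

A {\bf family} is a sequence $p=(p_h)_{h\in\mathcal H}$ of projections $p_h\in M_k(C(X)\otimes A(h))$, with $k$ independent of $h$. Each $p_h$ is Murray--von Neumann equivalent to a projection in $M_k(C(X)\otimes A_n)$, for some $n$ depending on $h$. The component of index 0 of that projection is a subbundle $F_h$ of $E_{n,0}^{\oplus k}$ over $X\times Y_n$. Let $c_p\in\Lambda[[T]]$ be the image of $(c_{F_h})_h$ under (\ref{spec}).

The monomial $\prod_{j\leq n}e_j^{k_j}$ has weight less than 1. By (\ref{cunit}) and the Whitney formula, $c_p$ therefore divides $c_\xi^k$ in $\Lambda[[T]]$. So $c_p$ is nonzero modulo $\mathfrak n$. We call its Weierstrass polynomial $P_p$ the {\bf core} of $p$.

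\begin{proposition}
The core depends only on the equivalence classes of the $p_h$. Moreover:
\\
1) $P_{p\oplus p'}=P_pP_{p'}$, and the core of the family of units is $c_\xi$;
\\
2) the core commutes with pull-back by continuous maps $X\to X$;
\\
3) for a line bundle $L$ on $X$, we have $P_{L\otimes p}(T)=P_p(T+c_1(L))$;
\\
4) if every $F_h$ has odd rank, then $P_p$ has odd degree.
\end{proposition}

\begin{proof}
Two choices of $F_h$ become isomorphic at a later stage of the inductive system. By (\ref{conn}), passing to a later stage adds to $F_h$ a bundle $\bigoplus_jW_j\otimes\eta_j$, where $W_j$ is a bundle on $X$ of rank at most $kk_j$. Modulo the classes of positive degree on $X\times Y$, the Chern polynomial of this bundle has constant term $\prod_je_j^{\operatorname{rank}W_j}$. This monomial has weight at most $k$. Hence $c_p$ is only multiplied by a unit, and $P_p$ is well defined.

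Properties 1), 2) and 3) follow from (\ref{cunit}), the corresponding properties of Chern polynomials, and uniqueness in the preparation theorem. For 3), note that $c_1(L)$ is nilpotent. So the substitution $T\mapsto T+c_1(L)$ is an automorphism of $\Lambda[[T]]$ and commutes with (\ref{spec}).

For 4), the reduction of $c_p$ modulo $\mathfrak n$ comes from the restrictions of the $F_h$ to products of quaternionic projective spaces. There the Chern classes $c_j$ with $j$ odd vanish. If the ranks are odd, only odd powers of $T$ occur.
\end{proof}

\begin{theorem}
For all sufficiently large $h$, and every $*$-homomorphism $\psi:\bar B\to A(h)$, the projection $\psi(1)$ is even.
\end{theorem}

\begin{proof}
Otherwise there are an infinite set $\mathcal H$ and $*$-homomorphisms $\psi_h:\bar B\to A(h)$, for $h\in\mathcal H$, with every $\psi_h(1)$ odd. We use the cores attached to this set $\mathcal H$.

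1) {\it A linear map.} Every bundle $W$ on $X\times Y$ embeds in some $\bar\xi^{\oplus k}$, since $W\subset\bar\xi\otimes\xi\otimes W$ and $\xi\otimes W$ embeds in a trivial bundle. So $W$ defines a projection in $M_k(C(X)\otimes\bar B)$, unique up to equivalence. Applying the maps $\mathrm{id}\otimes\psi_h$ gives a family, whose core we denote by $P_W$. Write formally $P_W=\prod_i(T+t_i)$ and consider
\[
\sum_ie^{zt_i}\in\Lambda[[z]],
\]
which is defined by Newton's formulas. This expression is additive in $W$. As the Chern character is a rational isomorphism, there is a unique $\Q$-linear map
\[
\Phi:H^{\mathrm{ev}}(X\times Y;\Q)\to\Lambda[[z]],\qquad\Phi(\ch W)=\sum_ie^{zt_i}.
\]

2) {\it Three properties of $\Phi$.} We say that the classes in $H^k(X)\otimes H^*(Y)$ have $X$-degree $k$.

(a) $\Phi$ preserves the $X$-degree. Indeed it commutes with pull-back by the doubling map of $X$, which acts by $2^k$ in $X$-degree $k$.

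(b) $\Phi(aw)=za\,\Phi(w)$ for $a\in H^2(X;\Z)$. Indeed Proposition 3.1 gives $\Phi(e^{na}w)=e^{zna}\Phi(w)$ for all $n\in\Z$. Both sides are polynomials in $n$, and we compare their linear terms.

(c) If $w$ has no component of degree zero, then $z$ divides $\Phi(w)$. To see this, note that the constant term of $\Phi(\ch W)$ is $\deg P_W\geq0$. It extends to a homomorphism $\deg:K^0(X\times Y)\to\Z$. Put $\mu=\deg(1)$. If $u$ has rank zero, then $17+nu$ is the class of a bundle for every $n\in\Z$. So $17\mu+n\deg(u)\geq0$ for all $n$, and $\deg(u)=0$.

The proof of (c) also shows that $\deg P_W=\mu\cdot\operatorname{rank}W$.

3) {\it The core of $\bar\xi$.} The family attached to $\bar\xi$ is $(\psi_h(1))_h$. By Proposition 3.1, its core has odd degree and divides $c_\xi$, which has degree 9. Hence $\mu=1$ and $P_{\bar\xi}=c_\xi$. In other words:
\begin{equation}\label{main}
\Phi(\ch\bar\xi)=9+\sum_{j=2}^6z^j\Omega_j .
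\end{equation}

4) {\it $\Phi$ comes from an algebra homomorphism.} Let $\rho=\sum_ia_iv_i$. It is the first Chern class of a line bundle, whose core has degree $\mu=1$. So $\Phi(e^\rho)=e^{zx}$ for some $x\in\mathfrak n$.

For $k\geq2$, the class $\rho^k$ is a sum of terms $a_ia_jw$ with $w$ of positive degree. By (b) and (c), $z^2$ divides $\Phi(\rho^k)$. Hence $x$ is the coefficient of $z$ in $\Phi(1)+\Phi(\rho)$. By (a):
\[
x=x_0+\sum_ia_iu_i,\qquad x_0\in H^{\mathrm{ev}}(Y;\K),\quad u_i\in H^{\mathrm{odd}}(Y;\K).
\]
Let $g$ be the endomorphism of the exterior algebra $H^*(Y;\K)$ with $g(v_i)=u_i$. The terms of $X$-degree $2j$ in $\Phi(e^\rho)=e^{zx}$ give:
\[
\Phi(\rho^{2j})=z^{2j}e^{zx_0}\,(1\otimes g)(\rho^{2j}).
\]
Now $\rho^{2j}=\sum_I\pm(2j)!\,a_Iv_I$, where $I$ runs over the sets of $2j$ indices and $a_I$, $v_I$ are the corresponding products. By (b), $\Phi(a_Iv_I)=z^ja_I\Phi(v_I)$, and by (a), $\Phi(v_I)$ has $X$-degree zero. Comparing the coefficients of the $a_I$, we obtain:
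\[
\Phi(w)=z^je^{zx_0}g(w)\qquad\text{for all }w\in H^{2j}(Y;\Q).
\]

5) {\it The contradiction.} Equation (\ref{main}) now reads:
\[
e^{zx_0}\Big(9+\sum_{j=2}^6(-z)^jg(\Omega_j)\Big)=9+\sum_{j=2}^6z^j\Omega_j .
\]
The coefficient of $z$ gives $x_0=0$. So $g(\Omega_j)=(-1)^j\Omega_j$ for $j=2,\dots,6$. Let $g_1$ be the graded endomorphism which sends $v_i$ to the component of $u_i$ of degree one. Taking components of degree $2j$, we get $g_1(\Omega_j)=(-1)^j\Omega_j$. Since $\K$ is formally real, this contradicts Proposition 2.1.
\end{proof}

\section{Remarks and Questions}

1) The conclusion of Theorem 2.2 concerns $K_0(A)$, so it survives perturbation. The square of an anti-automorphism of $A$ is never approximately inner, and never homotopic to the identity. For $q=\infty$ the same holds for all its nonzero even powers.
\\
2) The proof of Theorem 3.2 gives no explicit bound on $h$. Is $h=1$ enough?
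\\
3) Can a counterexample to Question 1.1 have stable rank one, or real rank zero?
\\
4) Is there a stable simple separable nuclear $C^*$-algebra which is isomorphic to its opposite and has no real structure? Step 3) of the proof of Theorem 3.2 depends on the unit.

\section{Appendix: The formally real field}

A field is {\bf formally real} if $-1$ is not a sum of squares in it. A commutative ring in which $-1$ is not a sum of squares has a homomorphism to such a field (\cite{BCR}, Theorem 4.3.7). We keep the notation $R_h$, $R$ and $\mathcal S$ of Section 3.

\begin{lemma}
There is a homomorphism from $R$ to a formally real field which sends no element of $\mathcal S$ to zero.
\end{lemma}

\begin{proof}
It suffices to show that $-1$ is not a sum of squares in $\mathcal S^{-1}R$. If it were, clearing denominators would give a relation
\[
f_0^2+f_1^2+\dots+f_m^2=0
\]
in $R$, with $f_0\in\mathcal S$. Choose $h\in\mathcal H$ larger than twice the weights of all the monomials which make up $f_0$. Lift the $h$-components of the $f_i$ to polynomials in $\Q[e_1,e_2,\dots]$, using the given monomial for $f_0$.

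Let $w$ be the least weight of a monomial occurring in one of these lifts. Then $2w<h$. The part of weight $2w$ of the sum of their squares is the sum of the squares of their parts of weight $w$. It is a sum of squares of rational polynomials which are not all zero, so it is nonzero.

On the other hand, $e_j^{d_j}$ has weight $h$. So the kernel of $\Q[e_1,e_2,\dots]\to R_h$ is spanned by monomials of weight greater than $h$. The sum of squares is therefore nonzero in $R_h$, a contradiction.
\end{proof}

\end{document}
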